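\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\alt}{\widetilde{\alpha}}
\newcommand{\V}{\widetilde{V}}
\newcommand{\M}{\widetilde{M}}
\newcommand{\dd}{\partial}
\newcommand{\ddd}{{\rm d}}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\ms}{\par\medskip}
\newcommand{\head}[1]{\par\bigskip\bigskip\centerline{\bf #1}\nobreak\bigskip\noindent}
\begin{document}
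\title[Valuations and spectrum]{Valuations, Hodge ideals and spectrum\\ of isolated hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every isolated hypersurface singularity we construct a divisorial valuation whose log discrepancy is at most the minimal exponent $\al_1$ and which bounds the Hodge ideals of all indices up to $\al_1+\frac12$. It follows that the spectrum always begins at least as densely as the degrees of monomials for some weights with sum $\al_1$. This gives sharp universal inequalities between spectral numbers, such as $\al_2\les\frac{n+1}{n}\al_1$ in $n$ variables. We characterize semi-weighted-homogeneous singularities by the $V$-filtration on the Jacobian ring, and by the spectrum alone when the ratios of the weights are at most $2$. The method also strengthens the inequality conjectured by Teissier and proved by Dirks and Musta\c{t}\u{a}.
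\end{abstract}
\maketitle

\centerline{\bf Introduction}
\bigskip\noindent
Let $f\in\mm^2\subset\OO:=\C\{x_1,\dots,x_n\}$ define an isolated singularity $Z$, where $\mm$ is the maximal ideal and $n\ges2$. Write $\mu$ for its Milnor number and
$$0<\al_1<\al_2\les\cdots\les\al_{\mu}<n$$
for its spectral numbers \cite{St}. We put $\al_j=\infty$ for $j>\mu$. The number $\al_1$ is the {\it minimal exponent} $\alt(f)$. Let $\V_f^{\be}\subset\OO$ be the microlocal $V$-filtration \cite{mic}, and set
$$I^{\la}=I^{\la}_f:=\V_f^{\,\al_1+\la}\qquad(0\les\la\les1).$$
By Musta\c{t}\u{a} and Popa \cite{MP}, this is $I_p(\al Z)+(f)$, where $I_p(\al Z)$ is the Hodge ideal with $\al+p=\al_1+\la$, $\al\in(0,1]$, $p\in\N$.

If $f$ is semi-weighted-homogeneous or Newton non-degenerate, these ideals are described by weights. Most of the results of Jung, Kim, Saito and Yoon \cite{JKSY} on Hodge ideals and the spectrum rest on this description. For general $f$ one would like to replace weights by valuations. This is possible for indices at most $1$, where $\V_f$ is the filtration by multiplier ideals \cite{BS}. For a rational singularity, however, we have $\al_1>1$, and all those multiplier ideals are trivial. Our main theorem supplies a valuation with no hypothesis on $f$. We denote by $A(v)$ the log discrepancy, see (1.4).

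\msn{\bf Theorem~1.} {\it There is a divisorial valuation $v$ centered at the origin such that}
$$A(v)\les\al_1,\qquad v(f)\ges1,\qquad v(I^{\la})\ges\la\quad\bigl(\forall\,\la\in[0,\tfrac12]\bigr).\leqno(1)$$

\ms For a weighted homogeneous polynomial, $v$ is the weighted order and $A(v)=\al_1$. The range of $\la$ cannot be enlarged, see Example~(4.1). Since $I^{1/2}$ contains the Jacobian ideal $(\dd f)$, Theorem~1 strengthens, for isolated singularities, the inequality $\lct\bigl((f)+(\dd f)^2\bigr)\les\al_1$ of Cluckers, Koll\'ar and Musta\c{t}\u{a} \cite{CKM}.

One application concerns the problem, going back to K.~Saito \cite{SaK2}, of how spectral numbers can be distributed. Hertling \cite{He} proposed an inequality for their variance, with equality in the weighted homogeneous case, but a counterexample has recently appeared \cite{Ce}. We show that weights do give a universal bound at the beginning of the spectrum (and hence, by symmetry, at its end).

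\msn{\bf Theorem~2.} {\it There are $w_1,\dots,w_n>0$ with $\sum_iw_i=\al_1$ such that}
$$\#\{j\mid\al_j-\al_1<\la\}\ \ges\ \#\bigl\{\nu\in\N^n\mid\textstyle\sum_iw_i\nu_i<\la\bigr\}\qquad\bigl(\forall\,\la\les\tfrac12\bigr).\leqno(2)$$

\msn{\bf Corollary~1.} {\it For $k\ges1$ and $m=\binom{n+k}{n}$, we have
$$\frac1m\sum_{j=1}^{m}\min\bigl(\al_j-\al_1,\tfrac12\bigr)\les\frac{k}{n+1}\,\al_1.\leqno(3)$$
If $\mu\ges2$, then
$$\al_2\les\tfrac{n+1}{n}\,\al_1,\leqno(4)$$
and equality in $(4)$ implies that $f$ has multiplicity $n/\al_1$.}

\ms These inequalities are sharp for every $n$ and $k$. Inequality (4) is reminiscent of that of Payne, P\'olya and Weinberger for the first two Dirichlet eigenvalues.

Another application is the recognition of weights. K.~Saito \cite{SaK1} proved that $f$ is weighted homogeneous in some coordinates if and only if $f\in(\dd f)$. The spectrum cannot detect this, being constant in $\mu$-constant families \cite{Va2}. It could at best detect that $f$ is {\it semi-weighted-homogeneous}. By this we mean that, in some coordinates and for some weights in $(0,\frac12]$, the function $f$ has weighted order $1$ and its initial form has an isolated singularity. For arbitrary $f$, define
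$$w_{f,i}:=\max\bigl\{\la\in(0,\tfrac12]\ \big|\ \dim\mm/(I^{\la}+\mm^2)<i\bigr\}\qquad(1\les i\les n).$$
These numbers depend only on the Jacobian ring with its $V$-filtration. For $f\in\mm^3$, the largest is $\min(\gamma_f-\al_1,\frac12)$, where $\gamma_f$ is the invariant used in \cite{JKSY}.

\msn{\bf Theorem~3.} {\it We always have $\sum_iw_{f,i}\les\al_1$. If equality holds, then $f$ has weighted order at least $1$ for the weights $w_{f,i}$ in suitable coordinates. Moreover $f$ is semi-weighted-homogeneous if and only if
$$\textstyle\sum_iw_{f,i}=\al_1\quad\text{and}\quad\prod_i\bigl(w_{f,i}^{-1}-1\bigr)=\mu,\leqno(5)$$
and its weights are then the $w_{f,i}$.}

\msn{\bf Corollary~2.} {\it Assume $f$ has the same spectrum as a weighted homogeneous isolated singularity with weights $w_1\les\cdots\les w_n\les\min(2w_1,\frac12)$. Then $f$ is semi-weighted-homogeneous with these weights.}

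\ms For such weights, this extends Varchenko's theorem \cite{Va3} on small $\mu$-constant deformations to all singularities with the same spectrum. By contrast, the embedded topological type does not in general determine even the multiplicity \cite{OA}. We do not know whether the hypothesis $w_n\les2w_1$ can be removed from Corollary~2.

The last application concerns hypersurface sections. Let $\theta$ be the smallest number such that $|x|^{\theta}\les C\,|\ddd f(x)|$ near $0$ for some $C$. Teissier \cite{Te} conjectured that $\alt(f)\ges\alt(f|_H)+\frac1{\theta+1}$ for a hyperplane $H$. This was proved by Dirks and Musta\c{t}\u{a} \cite{DM}, after partial results of Loeser and of Elduque and Musta\c{t}\u{a}.

\msn{\bf Theorem~4.} {\it Let $H=\{g=0\}$ be a smooth hypersurface through the origin such that $f|_H$ has an isolated singularity. If $g\in I^{\la}$ with $\la\les\frac12$, then $\alt(f)\ges\alt(f|_H)+\la$. For every such $H$ we have}
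$$\alt(f)-\alt(f|_H)\ \ges\ \min\bigl(\al_2-\al_1,\tfrac12\bigr)\ \ges\ \frac1{\theta+1}.\leqno(6)$$

\ms The ratio of the last two terms of (6) is unbounded, see Example~(4.3).

Theorems~1 and 4 come from a substitute for H\"older's inequality that remains valid for divergent integrals. An archimedean zeta function in several variables has poles along hyperplanes attached to valuations. We take a polar hyperplane responsible for the minimal exponent and follow it to points at which the zeta function is that of an isolated singularity on a ramified cover. The $V$-filtration of the cover then bounds the slope of the hyperplane. The pole we start from is provided by Loeser \cite{Lo} and by Davis, L\H{o}rincz and Yang \cite{DLY}. Several auxiliary devices are borrowed. Adding a power of a new variable is classical in the theory of the spectrum, ramified covers are used in \cite{DM}, perturbation by the square of an ideal appears in \cite{CKM}, and the passage to initial ideals in Theorem~2 follows de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}.

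Section~1 collects the known facts that we need. Section~2 treats zeta functions and contains the key Proposition~(2.2). The results above are deduced in Section~3, and Section~4 gives examples.

\head{1. Microlocal $V$-filtration and valuations}
This section fixes notation and states the background results. Subsections (1.1) and (1.3) also apply to functions of one variable.

\msn{\bf 1.1.~Microlocal $V$-filtration} (see \cite{mic}, \cite[1.3]{JKSY}). Put $\delta=\delta(t{-}f)$ and
$$M_f=\OO[\dd_t]\,\delta\ \subset\ \M_f=\OO[\dd_t,\dd_t^{-1}]\,\delta.$$
Both modules carry decreasing, left-continuous $V$-filtrations such that $\dd_tt-\be$ is nilpotent on $\Gr_V^{\be}$. The inclusion induces
$$\Gr_V^{\be}M_f\cong\Gr_V^{\be}\M_f\qquad(\be\notin\Z).\leqno(1.1.1)$$
The ideal $\V_f^{\be}$ consists of the $g\in\OO$ with $g\delta\in V^{\be}\M_f+\sum_{k\ges1}\OO\,\dd_t^{-k}\delta$. We have $\delta\in V^{\alt(f)}\M_f$, and $\dd_t^{-1}$ raises the index by $1$. Hence $I^0=\OO$ and $(f)+(\dd f)\subset I^1$, and
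$$g\in\V_f^{\be}\iff g\delta\in V^{\be}\M_f\qquad(\be\les\alt(f)+1).\leqno(1.1.2)$$

\msn{\bf 1.2.~Brieskorn lattice.} Let $H''_f=\Omega^n/\ddd f\wedge\ddd\Omega^{n-2}$. A class $[\omega]$ lies in $V^{\be}H''_f$ if and only if
$$\int_{\gamma(t)}\omega/\ddd f=O(t^{\be-1-\varepsilon})\qquad(t\to+0)$$
for every horizontal family of vanishing cycles $\gamma(t)$ and every $\varepsilon>0$. The quotient filtration on $H''_f/\dd_t^{-1}H''_f\cong\OO/(\dd f)$ has the spectral numbers as its jumps \cite{SS}, \cite{Va1}. It agrees with the quotient filtration of $\V_f$ by \cite[Proposition~1.4]{JKSY}. The kernels $\dd_t^{-1}H''_f$ and $(\dd f)$ of the two quotient maps both lie in index $\al_1+1$. For $\be\les\al_1+1$ we therefore have
$$g\in\V_f^{\be}\iff[g\,\ddd x]\in V^{\be}H''_f,\leqno(1.2.1)$$
$$\dim\OO/\V_f^{\be}=\#\{j\mid\al_j<\be\}.\leqno(1.2.2)$$
The number $\al_1$ has multiplicity one \cite[(1.1.4)]{JKSY}, so
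$$I^{\la}=\mm\qquad\bigl(0<\la\les\min(\al_2-\al_1,1)\bigr).\leqno(1.2.3)$$

Let $\rho:(\C^n,0)\to(\C^n,0)$ be a finite map such that $f\circ\rho$ has an isolated singularity. Since $\int_{\gamma}\rho^*\omega/\ddd(f\circ\rho)=\int_{\rho_*\gamma}\omega/\ddd f$, we get
$$[\omega]\in V^{\be}H''_f\ \Longrightarrow\ [\rho^*\omega]\in V^{\be}H''_{f\circ\rho}.\leqno(1.2.4)$$

Suppose $f$ is semi-weighted-homogeneous with weights $w_i\les\frac12$. Then $\al_1=\sum_iw_i$ and $\mu=\prod_i(w_i^{-1}-1)$, and the $V$-filtration on $\OO/(\dd f)$ is induced by the weighted order shifted by $\al_1$, see \cite[1.6]{JKSY}. The partial derivatives of $f$ have weighted order at least $\frac12$. Thus
$$I^{\la}=\{g\mid g\text{ has weighted order}\ges\la\}\qquad(\la\les\tfrac12).\leqno(1.2.5)$$

\msn{\bf 1.3.~Sums, restrictions and families.} For functions $f,h$ in disjoint sets of variables, the Thom--Sebastiani theorem of \cite{MSS} gives $\alt(f+h)=\alt(f)+\alt(h)$ and
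$$I^{\la}_{f+h}=\textstyle\sum_{\la'+\la''=\la}I_f^{\la'}I_h^{\la''},\leqno(1.3.1)$$
where the ideals are extended to the ring in all the variables. For $h=y^N$ with $N\ges2$ we have $\alt(h)=1/N$ and
$$I_h^{\la}=\bigl(y^{\min(\lceil N\la\rceil,\,N-1)}\bigr).\leqno(1.3.2)$$
We also use the following three assertions of \cite[Theorem~E]{MP}.

\smallskip
(i) We have $\alt(f|_H)\les\alt(f)$ for a smooth hypersurface $H\ni0$ with $f|_H\ne0$.

(ii) In an algebraic family, $\alt$ is lower semicontinuous for the Zariski topology.

(iii) If $f$ has multiplicity $d\ges2$, then $\alt(f)\les n/d$.

\msn{\bf 1.4.~Valuations.} A {\it divisorial valuation} over a smooth variety $X$ is $v=c\ord_E$, where $c\in\Q_{>0}$ and $E$ is a prime divisor on a smooth variety $Y$ with a proper birational morphism to $X$. Its log discrepancy is $A(v)=c\,(1+\ord_EK_{Y/X})$. If $v$ is centered at $0\in\C^n$, it extends to $\OO$. For any local coordinates we then have
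$$A(v)\ges\textstyle\sum_iv(x_i),\leqno(1.4.1)$$
with equality only if $v$ is the weighted order for the weights $v(x_i)$, see \cite[Section~5]{JM}.

Let $v$ be a divisorial valuation over $X\times\C^2$, with $u,y$ the coordinates of $\C^2$. Assume that its restriction $v_0$ to $\C(X)$ is non-trivial. Then $v_0$ is divisorial by Abhyankar's inequality, and
$$A(v)\ges A(v_0)+v(u)+v(y).\leqno(1.4.2)$$
Indeed, write $v_0=c\ord_D$ with $D\subset X'$. The center of $v$ on $X'\times\C^2$ dominates $D$. At its generic point, $D\times\C^2$ and $\{uy=0\}$ form a normal crossing divisor. So the log discrepancy of $v$ over $X'\times\C^2$ is at least $c+v(u)+v(y)$. Adding $c\ord_DK_{X'/X}$ gives (1.4.2).

\head{2. Archimedean zeta functions}
Here we relate the $V$-filtration to poles, and poles to valuations.

\msn{\bf 2.1.~Poles in one variable.} Let $U$ be a neighborhood of $0$ on which $f$ has no other critical point. The distribution $|f|^{-2s}$ on $U$, defined for ${\rm Re}\,s<0$, extends meromorphically to $s\in\C$. By Loeser \cite{Lo}, and by Davis, L\H{o}rincz and Yang \cite{DLY} for arbitrary singularities, we have:
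$$\text{If $\alt(f)\notin\Z$, then $|f|^{-2s}$ has a pole at $s=\alt(f)$.}\leqno(2.1.1)$$
The next lemma follows from this and the usual functional equation argument.

\msn{\bf Lemma~2.1.} (i) {\it Let $g$ be holomorphic on $U$ with $g\in\V_f^{\be}$ and $\be\les\alt(f)+1$. Then every non-integral pole of $g\,|f|^{-2s}$ is at least $\be$.}

(ii) {\it Assume $\alt(f)\notin\Z$, and let $\phi\in C_c^{\infty}(U)$ with $\phi(0)\ne0$. Then $\int|f|^{-2s}\phi$ has a pole at $s=\alt(f)$.}

\msn{\it Proof.} (i) Away from the origin all poles are integers, so we may shrink $U$. Let $P=\D[s]\,gf^s$, identified with $\D\langle\dd_tt,t\rangle\,g\delta\subset M_f$. Let $b(s)$ be the minimal polynomial of $s=-\dd_tt$ on $P/tP$. If $b(-\gamma)=0$, then $\Gr_V^{\gamma}P\ne0$. By (1.1.2) we have $P\subset V^{\be}\M_f$. So (1.1.1) shows that $\gamma\in\Z$ or $\gamma\ges\be$.

Iterating the relation $b(s)gf^s\in\D[s]\,gf^{s+1}$, we obtain operators $Q_k\in\D[s]$ with
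$$b(s)b(s+1)\cdots b(s+k-1)\,g|f|^{2s}=Q_k\bigl(gf^k|f|^{2s}\bigr).$$
The right-hand side is holomorphic for $2\,{\rm Re}\,s>-k$. The poles of $g|f|^{2s}$ are thus of the form $-\gamma-j$ with $j\in\N$, and (i) follows.

(ii) The polar coefficients of $|f|^{-2s}$ at $\alt(f)$ are annihilated by the $x_i$, by (i) and (1.2.3). They are real, so they are also annihilated by the $\bar x_i$. Hence they are multiples of the Dirac mass at $0$. By (2.1.1) they are not all zero. This proves the lemma.

\msn{\bf 2.2.~The key proposition.} Let $h\in\C[z_1,\dots,z_m]$, $m\ges2$, have an isolated singularity at $0$. Take $N\ges2$ with $N\alt(h)\in\Z$. Let $g\in\C[z,y]$ be such that $g(z,0)$ vanishes to order exactly one at $0$. For $M\ges1$ put
$$F=h(z)+y^N,\qquad F_M=F(z,y^M),\qquad g_M=g(z,y^M).$$
Thus $\alt(F_M)=\alt(h)+\frac1{NM}$.

\msn{\bf Proposition~2.2.} {\it Let $\la\in[0,1]$ and $\ka\ges0$. Assume the following.}

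\smallskip
(a) {\it The restrictions of $F$ to $\{g=0\}$ and $\{g=y=0\}$ have isolated critical points at $0$.}

(b) {\it We have $g_M\in I^{\la}_{F_M}$ for all $M$.}

(c) {\it We have $\alt\bigl(F_M|_{g_M=0}\bigr)\ges\alt(F_M)-\ka$ for all $M$.}

\smallskip\noindent
{\it Then any log resolution of $\{Fyg=0\}\subset\C^{m+1}$ carries a prime divisor $E$ with $\ord_EF>0$ such that $v=\ord_E/\ord_EF$ satisfies}
$$v(y)=\tfrac1N,\qquad A(v)\les\alt(F),\qquad\min(\la,1-\ka)\les v(g)\les\ka.\leqno(2.2.1)$$

\msn{\it Proof.} Choose local coordinates $(z',y,g)$, where $z'$ consists of $m-1$ of the $z_i$. Let $U$ be a small polydisc in these coordinates. By (a), we may assume that neither $F$ nor its restriction to $\{y=0\}$, $\{g=0\}$ or $\{y=g=0\}$ has a critical point in $U\setminus\{0\}$. Fix $\phi\in C^{\infty}_c(U)$ with $\phi(0)\ne0$. Using Lebesgue measure in these coordinates, set
$$\zeta(s,a,b)=\int_U|F|^{-2s}\,|y|^{2a-2}\,|g|^{2b-2}\,\phi.$$
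This converges for ${\rm Re}\,s<0$, ${\rm Re}\,a>0$, ${\rm Re}\,b>0$. Computing it on the given resolution as in \cite{At}, we see that it extends meromorphically to $\C^3$. Its polar locus is a locally finite union of hyperplanes of the form
$$s\ord_EF=A(\ord_E)+k+(a-1)\ord_Ey+(b-1)\ord_Eg\qquad(k\in\N).\leqno(2.2.2)$$

\msn{\bf Step 1}: {\it Ramified covers.} For $M,K\ges1$, let
$$\rho(z',\eta,\xi)=(z',\eta^M,\xi^K),\qquad F_{M,K}=F\circ\rho.$$
Then $F_{M,1}$ is $F_M$ written in the coordinates $(z',y,g_M)$. A critical point of $F_{M,K}$ maps to a critical point of $F$ or of one of the three restrictions above. So $F_{M,K}$ has no critical point in $\rho^{-1}(U)$ other than $0$. Restricting to $\{\xi=0\}$ and using (1.3)(i) and (c), we get
$$\alt(F_{M,K})\ges\alt(F_M)-\ka.\leqno(2.2.3)$$
For $j\in\N$, a change of variables gives the identity of meromorphic functions of $s$
$$\zeta\bigl(s,\tfrac1M,j+\tfrac1K\bigr)=MK\int_{\rho^{-1}(U)}|F_{M,K}|^{-2s}\,|\xi^{jK}|^2\,\rho^*\phi.\leqno(2.2.4)$$

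\msn{\bf Step 2}: {\it Choice of $E$.} Take $j=0$, $K=1$ and $M\ges2$, so that $\alt(F_M)\notin\Z$. By (2.2.4) and Lemma~(2.1)(ii), the polar locus of $\zeta$ contains all the points
$$\bigl(\alt(h)+\tfrac1{NM},\ \tfrac1M,\ 1\bigr).$$
These form a bounded set, so one component $L$ of the polar locus contains infinitely many of them. Then $L$ contains the line $\{s=\alt(h)+a/N,\ b=1\}$.

Write $L$ in the form (2.2.2). If $\ord_EF$ were zero, this inclusion would force $\ord_Ey=0$ and $A(\ord_E)+k=0$, which is impossible. So $v=\ord_E/\ord_EF$ is defined. Comparing coefficients gives
$$v(y)=\tfrac1N,\qquad A(v)+k/\ord_EF=\alt(h)+\tfrac1N=\alt(F).$$
This proves the first two assertions of (2.2.1), and shows that $L$ is the graph of
$$\sigma(a,b):=\alt(h)+a/N+(b-1)\,v(g).$$

\msn{\bf Step 3}: {\it Other points of $L$.} Let $B\subset\C^2$ be the set of $(a,b)$ such that the point $(\sigma(a,b),a,b)$ lies on another polar hyperplane, or the leading Laurent coefficient of $\zeta$ along $L$ vanishes there, or $\sigma(a,b)\in\Z$. This is a proper closed analytic subset of $\C^2$. If $a,b>0$ and $(a,b)\notin B$, then $\sigma(a,b)$ is a non-integral pole of $\zeta(\,\cdot\,,a,b)$.

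Fix $j\in\N$. A holomorphic function near $(0,j)$ which vanishes at $(\frac1M,j+\frac1K)$ for all large $M$ and $K$ is zero, by the identity theorem in each variable. Hence there are pairs $(M,K)$, with $K$ arbitrarily large, for which (2.2.4) has a non-integral pole at
$$s=\alt(F_M)+\bigl(j-1+\tfrac1K\bigr)\,v(g).\leqno(2.2.5)$$

\msn{\bf Step 4}: {\it Bounds for $v(g)$.} First take $j=0$. By Lemma~(2.1)(i), the pole (2.2.5) is at least $\alt(F_{M,K})$. With (2.2.3) this gives $(1-\frac1K)\,v(g)\les\ka$. Letting $K\to\infty$, we get $v(g)\les\ka$.

Now take $j=2$, and put $\be=\alt(F_M)+\min(\la,1-\ka)$. By (b) and (1.2.1),
$$[\xi\,\ddd z'\wedge\ddd\eta\wedge\ddd\xi]\in V^{\be}H''_{F_{M,1}}.$$
Pulling back by $\xi\mapsto\xi^K$ and using (1.2.4), we get
$$[\xi^{2K-1}\,\ddd z'\wedge\ddd\eta\wedge\ddd\xi]\in V^{\be}H''_{F_{M,K}}.$$
We have $\be\les\alt(F_{M,K})+1$ by (2.2.3). So (1.2.1) shows that $\xi^{2K-1}$ belongs to the ideal $\V^{\be}_{F_{M,K}}$, and hence so does $\xi^{2K}$. By Lemma~(2.1)(i), the pole (2.2.5) is at least $\be$. This means that
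$$\bigl(1+\tfrac1K\bigr)\,v(g)\ges\min(\la,1-\ka).$$
Letting $K\to\infty$ completes the proof of the proposition.

\head{3. Proofs of the theorems and corollaries}
We apply Proposition~(2.2) twice: to a suspension of $f$ in (3.1), and to $f$ itself in (3.6). By finite determinacy we may assume that $f$ is a polynomial. The $I^{\la}$ have finite colength, and we regard them also as ideals of $\C[x]$ with no zero outside the origin. Fix an even integer $N>0$ with $N\al_j\in\Z$ for all $j\les\mu$. By (1.2.2) we have $I^{\la}=I^{\lceil N\la\rceil/N}$, so it suffices to prove (1) and (2) for $\la\in\frac1N\Z$.

\msn{\bf 3.1.~Proof of Theorem~1.} Put $h=f(x)+u^2$, so that $F=f+u^2+y^N$. Consider the ideal
$${\mathfrak b}=\textstyle\sum_{k=0}^{N/2}\,y^k\,I^{\frac12-\frac kN}\,\C[x,y].$$
All its elements vanish at the origin. Let $W$ be the vector space spanned by finitely many generators of ${\mathfrak b}$, and put $g=u+G$ with $G\in W$. We check the hypotheses of Proposition~(2.2) with $\la=\ka=\frac12$ for very general $G$.

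By (1.3.2) we have $u\in I^{1/2}_{u^2}$ and $y^{kM}\in I^{k/N}_{y^{NM}}$. So (b) holds for every $G$ by (1.3.1). The restriction of $F_M$ to $\{g_M=0\}$ is
$$f(x)+y^{NM}+G(x,y^M)^2.$$
Conditions (a) and (c) therefore hold for $G=0$. Condition (a) is Zariski open in $G$. By (1.3)(ii), condition (c) holds for all $M$ when $G$ lies outside a countable union of proper subvarieties of $W$.

Take a log resolution of the ideal $Fy\cdot(u,{\mathfrak b})$. By Bertini's theorem, for general $G$ the pull-back of ${\rm div}\,g$ is the divisor defined by $(u,{\mathfrak b})$ plus a smooth divisor. The latter is transversal to the normal crossing divisor of the resolution and shares no component with it. So this is also a log resolution of $\{Fyg=0\}$, and
$$\ord_Eg=\ord_E(u,{\mathfrak b})\quad\text{whenever}\quad\ord_EF>0.$$

Choose $G$ with all these properties. Proposition~(2.2) gives a valuation $v$ with
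$$v(F)=1,\qquad v(y)=\tfrac1N,\qquad v\bigl((u,{\mathfrak b})\bigr)=\tfrac12,\qquad A(v)\les\al_1+\tfrac12+\tfrac1N.$$
By the definition of ${\mathfrak b}$, we get $v\bigl(I^{\frac12-\frac kN}\bigr)\ges\frac12-\frac kN$ for $0\les k\les N/2$. Since $f=F-u^2-y^N$, we also get $v(f)\ges1$.

The restriction $v_0$ of $v$ to $\C(x)$ is positive on the $\mm$-primary ideal $I^{1/2}$. It is thus non-trivial and centered at the origin. By (1.4.2) it is divisorial with $A(v_0)\les\al_1$. So $v_0$ satisfies (1), and Theorem~1 is proved.

\msn{\bf 3.2.~Proof of Theorem~2.} Put $D=(N/2)!$ and
$${\mathfrak c}=\textstyle\sum_{k=1}^{N/2}\bigl(I^{k/N}\bigr)^{D/k}\subset\C[x].$$
The valuation of Theorem~1 has $v({\mathfrak c})\ges D/N$, so $\lct({\mathfrak c})\les N\al_1/D$. Fix a monomial order. The initial ideal $\ini({\mathfrak c})$ is a flat limit of translates of ${\mathfrak c}$ under the torus. Semicontinuity of the log canonical threshold then gives $\lct(\ini({\mathfrak c}))\les\lct({\mathfrak c})$, as in \cite{dFEM}.

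The threshold of a monomial ideal is computed by a monomial valuation \cite{Ho}. So there are weights $w_i\ges0$ with $\sum_iw_i=\al_1$ for which $\ini({\mathfrak c})$ has weighted order at least $D/N$. They are positive because $\ini({\mathfrak c})$ has finite colength. Since $\ini({\mathfrak c})\supset\ini(I^{k/N})^{D/k}$, the ideal $\ini(I^{k/N})$ contains no monomial of weight less than $k/N$. It has the same colength as $I^{k/N}$. Thus (2) follows from (1.2.2).

\msn{\bf 3.3.~Proof of Corollary~1.} Let $e_1\les e_2\les\cdots$ be the numbers $\sum_iw_i\nu_i$ for $\nu\in\N^n$, listed with multiplicity. By (2) we have $\min(\al_j-\al_1,\frac12)\les e_j$ for all $j$. The mean of $e_1,\dots,e_m$ is at most the mean weight of the $m$ monomials of degree at most $k$, which is $\frac k{n+1}\sum_iw_i$. This proves (3).

Taking $k=1$ gives $\min(\al_2-\al_1,\frac12)\les\al_1/n$. If $\mu\ges2$, then $\al_1<\al_{\mu}=n-\al_1$, so $\al_1/n<\frac12$ and (4) follows.

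Suppose equality holds in (4). Then $\mm=I^{\al_1/n}$ by (1.2.3), so the valuation of Theorem~1 has $v(x_i)\ges\al_1/n$ for all $i$. By (1.4.1), it is $\al_1/n$ times the order of vanishing at $0$. As $v(f)\ges1$, the multiplicity of $f$ is at least $n/\al_1$. The reverse inequality is (1.3)(iii).

\msn{\bf 3.4.~Proof of Theorem~3.} Lifting a basis of $\mm/\mm^2$ adapted to the images of the $I^{\la}$, we find coordinates with $x_i\in I^{w_{f,i}}$. Theorem~1 and (1.4.1) give
$$\textstyle\sum_iw_{f,i}\les\sum_iv(x_i)\les A(v)\les\al_1.$$
If the two ends are equal, then $v$ is the weighted order with weights $w_{f,i}$. So $f$ has weighted order $r=v(f)\ges1$.

In this situation a theorem of Furuya and Tomari \cite{FT} states that $\mu\ges\prod_i(r/w_{f,i}-1)$, with equality if and only if the initial form of $f$ has an isolated singularity. Hence (5) implies that $r=1$ and that $f$ is semi-weighted-homogeneous with weights $w_{f,i}$.

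Conversely, let $f$ be semi-weighted-homogeneous with weights $w_1\les\cdots\les w_n\les\frac12$. Then $w_{f,i}=w_i$ by (1.2.5), and (5) holds. This proves Theorem~3.

\msn{\bf 3.5.~Proof of Corollary~2.} We have $\al_1=\sum_iw_i$ and $\mu=\prod_i(w_i^{-1}-1)$. Apply (1.2.2) to $f$, and (1.2.2) and (1.2.5) to the weighted homogeneous singularity. This shows that $\dim\OO/I_f^{w_i}$ is the number of monomials of weight less than $w_i$. Since $w_i\les2w_1$, these monomials are among $1,x_1,\dots,x_{i-1}$. So $\dim\mm/I_f^{w_i}<i$, and hence $w_{f,i}\ges w_i$. The inequality of Theorem~3 forces $w_{f,i}=w_i$ for every $i$. Thus (5) holds, and the corollary follows.

\msn{\bf 3.6.~Proof of Theorem~4.} We may replace $g$ by a Taylor polynomial of high degree. This changes neither its class modulo $I^{\la}$ nor, by finite determinacy, the right equivalence class of $f|_H$.

Apply Proposition~(2.2) to $h=f$ and this $g$, with $\ka=\alt(f)-\alt(f|_H)$. Condition (a) is clear, and (b) and (c) follow from the Thom--Sebastiani theorem in (1.3). We obtain $\min(\la,1-\ka)\les\ka$. So either $\la\les\ka$ or $\frac12\les\ka$, and in both cases $\la\les\ka$. This is the first assertion. With (1.2.3), it gives the first inequality of (6).

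Since $\theta\ges1$, the second inequality of (6) amounts to $\mm\subset I^{1/(\theta+1)}$. By left continuity it is enough to show that $x_i\in I^{j/(j+k)}$ for all integers $j\ges2$ and $k>j\theta$. Consider the family
$$\Phi_c=f+y^{j+k}+c\,x_iy^k\qquad(|c|<1).$$
At a critical point near $0$ with $y\ne0$, we would have $|y|^j\les|x|$ and $|x|^{\theta}\les C|y|^k$. This is impossible for small $y$, as $k>j\theta$. So the origin is the only critical point of $\Phi_c$ in a fixed neighborhood, and the family is $\mu$-constant.

By Varchenko \cite{Va3}, the derivative of a $\mu$-constant family $\Phi_c$ at $c=0$ lies in the part of index $\alt(\Phi_0)+1$ of the $V$-filtration on the Jacobian ring. Hence $x_iy^k\in I^1_{\Phi_0}$. Taking the coefficient of $y^k$ in (1.3.1), and using (1.3.2) with $k\les(j+k)-2$, we get $x_i\in I_f^{j/(j+k)}$. This proves Theorem~4.

\head{4. Examples}
The examples below show how sharp the statements are.

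\msn{\bf 4.1.~Example.} For $f=\sum_ix_i^2$ we have $\al_1=n/2$ and $I^{\la}=\mm$ for $0<\la\les1$. By (1.4.1), no valuation with $A(v)\les\al_1$ satisfies $v(I^{\la})\ges\la$ for any $\la>\frac12$. So the range in Theorem~1 is optimal.

For a semi-weighted-homogeneous function, (2) is an equality for its own weights, by (1.2.5). If moreover $w_n\les2w_1$, then (3) is an equality for $k=1$. For $f=\sum_ix_i^d$, equality holds in (3) when $d\ges2k$, and in (4) when $d\ges3$.

\msn{\bf 4.2.~Example.} Let $f=x^6+x^2y^4+y^e$ with $e>6$. This function is non-degenerate. Its spectral numbers less than $1$ are therefore the values less than $1$ of
$$\min\Bigl(\frac{i+j}6,\ \frac{(e-4)i+2j}{2e}\Bigr)\qquad(i,j\ges1),$$
see \cite{St}. Thus $\al_1=\frac13$ and $\al_2=\al_3=\frac12$. Equality holds in (4), and $w_{f,1}=w_{f,2}=\frac16$. However, $\mu=e+19>25$. So the second condition of (5) does not follow from the first, and the equality case of Corollary~1 includes functions which are not semi-weighted-homogeneous.

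\msn{\bf 4.3.~Example.} Let $f=x^5+x^2y^3+y^e$ with $e>5$. The same computation gives $\al_1=\frac25$ and $\al_2=\frac12+\frac1{2e}$, so $\al_2-\al_1>\frac1{10}$. Restricting $\ddd f$ to the $y$-axis shows that $\frac1{\theta+1}\les\frac1e$. As $e\to\infty$, Teissier's bound tends to $0$, while the bound of Theorem~4 stays above $\frac1{10}$. The actual value of $\alt(f)-\alt(f|_H)$ for a general line $H$ is $\frac15$.

\end{document}
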